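# Pointwise limit laws and sharp uniform rates for empirical optimal transport maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q_n$ be the quadratic optimal transport map from a smooth reference measure to the empirical measure of $n$ samples from a smooth law, and let $Q$ be the population map. We find the limit law of $Q_n(z)-Q(z)$ at every interior point, in every dimension $d\ge2$. In the plane the limit is Gaussian, and the influence-function expansion conjectured by González-Sanz, Sheng, Wu and Avella Medina holds. For $d\ge3$ that conjecture is false. Instead, $n^{1/d}(Q_n(z)-Q(z))$ converges in total variation, at a polynomial rate, to a linear image of the displacement of the optimal Lebesgue-to-Poisson allocation. We also prove an exponential deviation inequality up to the boundary and determine the exact order of $\|Q_n-Q\|_\infty$.

## 1. Introduction

### Setting

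Throughout, $d\ge2$, and $\mu=f\,dx$ and $P=p\,dy$ are probability measures on bounded convex open sets $\Omega,\Omega'\subset\mathbb R^d$ with $C^{2,1}$ boundaries. The densities are positive and $C^{1,\alpha}$ on the closures, with $0<\alpha<1$. These are the assumptions of [GSWA].

Let $Q=\nabla\varphi$ be the Brenier map from $\mu$ to $P$, also called the transport quantile function. By [Ca, CLW], $Q$ is a $C^{1,\alpha}$ diffeomorphism of $\overline\Omega$ onto $\overline{\Omega'}$, and $A=\nabla Q$ is uniformly positive definite.

Let $X_1,\dots,X_n$ be i.i.d. with law $P$, let $P_n$ be their empirical measure, and let $Q_n=\nabla\varphi_n$ be the Brenier map from $\mu$ to $P_n$. It is constant on $n$ convex cells. On a cell boundary it may take the value of any adjacent cell, and our statements hold for every such choice.

It is proved in [GSWA] that the influence function
$$I(y;z)=\lim_{t\downarrow0}t^{-1}\big(Q_{(1-t)P+t\delta_y}(z)-Q(z)\big)$$
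exists for $z\in\Omega$ and $y\ne Q(z)$, and that it has infinite variance. Conjecture 4.4 there states that
$$r_n\big(Q_n(z)-Q(z)\big)=\frac{r_n}{n}\sum_{i=1}^nI(X_i;z)+o_{\mathbb P}(1),\qquad r_n=\begin{cases}\sqrt{n/\log n},&d=2,\\ n^{1/d},&d\ge3.\end{cases}\tag{1}$$
For $d\ge3$ this predicts a heavy-tailed stable limit.

### Previous results

*Rates.* The bound $\mathbb E\|Q_n-Q\|^2_{L^2(\mu)}\le Cr_n^{-2}$ follows from the stability theorem of [M1] and known matching rates. Uniform consistency is studied in [CGHH, GS]. For $d\ge3$, combining the $L^2$ bound with monotonicity gives an interior uniform rate of only $n^{-2/(d(d+2))}$.

*Limit laws after smoothing or averaging.* Pointwise central limit theorems are known for kernel-smoothed estimators on the torus [M2]. For $d\le3$ there are central limit theorems for $\varphi_n$ in $L^q$ [GMS] and for integral functionals of $Q_n$ [GSWA, Ko]. Kono [Ko] shows that $Q_n-Q$ has no nonzero limit in $L^2(\mu)$ under any normalization.

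*The uniform measure on the torus.* Here more is known. Ambrosio, Glaudo and Trevisan [AGT] linearize the planar map in $L^2$. Goldman, Huesmann and Otto [GHO] control the displacement down to the microscopic scale. Goldman and Huesmann [GH] obtain Gaussian limits for averaged displacements in $d=2,3$, so Gaussian behaviour in the plane is not new for that model. Fluctuations of the cost are determined in [FM, Fe]. For bipartite matching with power costs, [GKT] bounds all moments of the displacement up to logarithms.

*Infinite volume.* Let $\Pi$ be a unit Poisson process in $\mathbb R^d$. An *allocation* is a map $T:\mathbb R^d\to\Pi$ that depends on $\Pi$ in a translation-equivariant way and has all fibres of volume one. Huesmann and Sturm [HS] proved that for $d\ge3$ the minimum of $\mathbb E|T(0)|^2$ is finite and is attained by a unique allocation.

To my knowledge, the limit law of $Q_n(z)$ was not known for any $d\ge3$. In the present setting, the pointwise rate and the uniform rate were also open.

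### New results

Put $\ell(t)=1$ if $d\ge3$, and $\ell(t)=\log(2+1/t)$ if $d=2$.

**Theorem A.** *There are $c,C>0$, depending only on $\mu$ and $P$, such that for all $n\ge1$, $t>0$ and $z\in\overline\Omega$,*
$$\mathbb P\big(|Q_n(z)-Q(z)|>t\big)\le C\exp\big(-c\,nt^d/\ell(t)\big).$$
*With probability tending to one, $\sup_{\overline\Omega}|Q_n-Q|$ lies between two constant multiples of*
$$(\log n/n)^{1/d}\quad(d\ge3),\qquad\qquad (\log n)/\sqrt n\quad(d=2).$$

For $z\in\Omega$ define
$$\Theta_z=\big(f(z)\,p(Q(z))\big)^{-1/(2d)}A(z)^{1/2}.$$

**Theorem B.** *Let $d=2$. Then (1) holds at every $z\in\Omega$, and*
$$\sqrt{n/\log n}\,\big(Q_n(z)-Q(z)\big)\Rightarrow\mathcal N\big(0,\Theta_z^2/(8\pi)\big).$$
*At finitely many distinct points the convergence is joint, with independent limits.*

**Theorem C.** *Let $d\ge3$, and let $T,T_1,T_2,\dots$ be independent copies of the Huesmann–Sturm allocation.*

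*(i) There is $\kappa=\kappa(d,\alpha)>0$ such that, for any distinct $z_1,\dots,z_k\in\Omega$ and some $C$ independent of $n$,*
$$d_{TV}\Big(\big(n^{1/d}(Q_n(z_j)-Q(z_j))\big)_{j\le k},\ \big(\Theta_{z_j}T_j(0)\big)_{j\le k}\Big)\le Cn^{-\kappa}.$$

*(ii) The limit satisfies $e^{-|B_1|t^d}\le\mathbb P(|T(0)|>t)\le Ce^{-ct^d}$. In contrast, for $z\in\Omega$ and $t\ge1$,*
$$\liminf_{n\to\infty}\mathbb P\Big(\Big|n^{1/d-1}\sum_iI(X_i;z)\Big|>t\Big)\ge c\,t^{-d/(d-1)}.$$
*Hence (1) fails for every $\mu$, $P$ and $z$.*

By Theorem A, all moments converge in Theorems B and C. Dominated convergence then gives the exact asymptotic risk. For instance, for $d\ge3$ and every $q>0$,
$$n^{q/d}\,\mathbb E\int|Q_n-Q|^q\,d\mu\longrightarrow\int\mathbb E|\Theta_zT(0)|^q\,d\mu(z).$$

The proof has two main parts. First, we test the transport equation against regularized Green functions, using an identity from [GSWA, GMS]. The resulting estimate is scale-critical, and we close it by a blow-up argument and the Jörgens–Calabi–Pogorelov theorem. Second, we prove a deterministic large-scale Hölder estimate for the difference of two semi-discrete potentials (Theorem D). It shows that for $d\ge3$ the map near $z$ is asymptotically determined by the sample near $Q(z)$.

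**Notation.** We write $v=\varphi_n-\varphi$, $D=\nabla v=Q_n-Q$, and $Pg=\int g\,dP$. Fix a smooth radial probability density $\eta$ compactly supported in $B_1$, and put $\eta_r=r^{-d}\eta(\cdot/r)$. The fundamental solution of $-\Delta$ is $\Gamma$. Constants $c,C$ may change from line to line.

## 2. The linearized equation

For $\zeta\in C_c^\infty(\Omega)$ with $\int\zeta=0$, there is a unique $g=g_\zeta\in C^{2,\alpha}(\overline{\Omega'})$ with $Pg=0$ and
$$\int\nabla g(Q(x))\cdot\nabla\xi(x)\,d\mu(x)=\int\zeta\xi\,dx\qquad\text{for all }\xi\in H^1(\Omega).\tag{2}$$
Indeed, in the variable $y=Q(x)$ this is the equation $-f\operatorname{tr}(A\nabla^2g)-\nabla f\cdot\nabla g=\zeta$, with boundary condition $\mathbf n\cdot\nabla g=0$, where $\mathbf n$ is the normal to $\Omega$ at $x$. The coefficients are $C^\alpha$. The boundary field is $C^{1,\alpha}$, and it is oblique because the normal to $\Omega'$ is parallel to $A^{-1}\mathbf n$. The problem is Fredholm of index zero [GT, §6.7]. Its kernel consists of the constants, so $\int\zeta=0$ is the only solvability condition.

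The function $G=G_\zeta=g_\zeta\circ Q$ solves the Neumann problem $-\operatorname{div}(a\nabla G)=\zeta$, where $a=fA^{-1}$. Local boundedness for this problem, Poincaré's inequality, and the interior and boundary Schauder estimates [GT, Ch. 6] give the following standard bound. For $x\in\overline\Omega$, bounded $s$, and $U=\Omega\cap B_s(x)$,
$$|\nabla g(Q(x))|+s|\nabla^2g(Q(x))|\le C\big(s^{-d/2}\|\nabla G\|_{L^2(U)}+s\|\zeta\|_{L^\infty(U)}+s^2\|\nabla\zeta\|_{L^\infty(U)}\big).\tag{3}$$

For $x_0\in\overline\Omega$ and $r\le1$, an *$(x_0,r)$-atom* is a function $\zeta\in C_c^\infty(\Omega\cap B_r(x_0))$ with $\int\zeta=0$ and $|\nabla\zeta|\le r^{-d-2}$.

**Lemma 1.** *For an $(x_0,r)$-atom and $k=0,1,2$,*
$$|\nabla^kg_\zeta(y)|\le C\big(r+|y-Q(x_0)|\big)^{1-d-k}.$$

*Proof.* The energy identity and Poincaré's inequality on the convex set $\Omega\cap B_r(x_0)$ give $\|\nabla G\|_2\le Cr^{-d/2}$.

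Let $s\ge2r$, let $F$ be a smooth vector field compactly supported in $\Omega\setminus\overline{B_s(x_0)}$, and put $\xi=G_{-\operatorname{div}F}$. Then $\|\nabla\xi\|_2\le C\|F\|_2$, so (3) gives $|\nabla\xi|\le Cs^{-d/2}\|F\|_2$ on $\Omega\cap B_r(x_0)$. Since $\zeta$ has mean zero and $\|\zeta\|_1\le C/r$,
$$\Big|\int F\cdot\nabla G\Big|=\Big|\int\zeta\xi\Big|\le Cs^{-d/2}\|F\|_2.$$
Thus $\|\nabla G\|_{L^2(\Omega\setminus B_s(x_0))}\le Cs^{-d/2}$. Apply (3) with $s=r$ if $|x-x_0|\le4r$, and with $s=|x-x_0|/2$ otherwise. This proves the cases $k=1,2$.

The set $\overline\Omega$ is bi-Lipschitz equivalent to a closed ball. In a ball, two points can be joined by a segment from the farther one towards $x_0$, followed by an arc on a sphere centred at $x_0$. Integrating $\nabla G$ along this path gives
$$|G(x)-G(x')|\le C(r+|x-x_0|)^{1-d}+C(r+|x'-x_0|)^{1-d}.$$
Averaging over $x'\sim\mu$ proves the case $k=0$. ∎

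We measure the error near $x\in\overline\Omega$ by
$$M(x)=\min\big\{s\ge0:\ |D(x')|\le s^{3/4}(s+|x'-x|)^{1/4}\ \text{ for all }x'\in\overline\Omega\big\}.$$
Note that $|D(x)|\le M(x)\le\|D\|_\infty$.

**Lemma 2.** *If $\zeta$ is an $(x_0,r)$-atom and $M(x_0)\le r$, then*
$$\Big|\int\zeta v-P_ng_\zeta\Big|\le C\min\big\{M(x_0)^{3/2}r^{-1/2},\ \|D\|_\infty^2\,r^{-1}\big\}.$$

*Proof.* By (2) and the push-forward relations,
$$P_ng-\int\zeta v=\int\big[g(Q+D)-g(Q)-\nabla g(Q)\cdot D\big]\,d\mu.$$
The segment $[Q(x),Q_n(x)]$ lies in $\overline{\Omega'}$. For each $\varepsilon>0$ we have $|D(x)|\le\varepsilon|x-x_0|+C_\varepsilon r$. Hence every point $y$ of the segment satisfies $r+|y-Q(x_0)|\ge c(r+|x-x_0|)$. By Lemma 1, the integrand is bounded by $C|D(x)|^2(r+|x-x_0|)^{-d-1}$. Both estimates follow by integration. ∎

For $x\in\overline\Omega$ and $r\le1$, choose a ball $B_{r'}(x')\subset\Omega\cap B_r(x)$ with $r'\ge cr$. Take $B_r(x)$ itself when it lies in $\Omega$. Put
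$$\eta_{x,r}=\eta_{r'}(\cdot-x'),\qquad g_{x,r}=\big(g_{-\partial_j\eta_{x,r}}\big)_{j\le d}.$$
Each $\partial_j\eta_{x,r}$ is a bounded multiple of an atom, so Lemma 2 compares $\int\eta_{x,r}D$ with $P_ng_{x,r}$.

By [GSWA, Theorem 3.1], $I(y;\cdot)$ is the gradient of the Neumann function $N_y$, which is $C^2$ away from $Q^{-1}(y)$ and satisfies $\int\zeta N_y=g_\zeta(y)$. Hence $g_{z,r}(y)\to I(y;z)$ as $r\to0$, for $y\ne Q(z)$. Lemma 1 and dominated convergence give $PI(\cdot;z)=0$.

### Normalization at an interior point

Given $z\in\Omega$, change variables by
$$x\mapsto\Theta_z^{-1}A(z)(x-z),\qquad y\mapsto\Theta_z^{-1}(y-Q(z)).$$
The two matrices are the same positive multiple of $A(z)^{1/2}$ and $A(z)^{-1/2}$, so Brenier maps become Brenier maps. In these *normalized coordinates*,
$$z=Q(z)=0,\qquad A(0)=\mathrm{Id},\qquad f(0)=p(0)=1.$$
The original $D(z)$ and $I(\cdot;z)$ are recovered by multiplying by $\Theta_z$. Constants in normalized coordinates are uniform for $z$ in compact subsets of $\Omega$. Put
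$$I^0(y)=-\nabla\Gamma(y)=\frac{y}{|\partial B_1|\,|y|^d},\qquad\beta=\frac d{d-1-\alpha/2}.$$
Then $\beta>2$ if $d=2$, and $\beta<2$ if $d\ge3$.

**Lemma 3.** *In normalized coordinates, every $(0,r)$-atom with $r$ small satisfies $\|g_\zeta-\Gamma*\zeta\|_{L^\beta(P)}\le C$. Consequently $I(\cdot;0)-I^0\in L^\beta(P)$.*

*Proof.* The function $g^0=\Gamma*\zeta$ satisfies $|g^0|\le C|x|^{1-d}$ and $|\nabla g^0|\le C|x|^{-d}$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$. Then $W=G_\zeta-\chi g^0$ solves the Neumann problem
$$-\operatorname{div}(a\nabla W)=\operatorname{div}F+h,$$
where $F=(a-\mathrm{Id})\nabla(\chi g^0)$ and $h=2\nabla\chi\cdot\nabla g^0+g^0\Delta\chi$.

Here $h$ is bounded and $|F|\le C|x|^{\alpha-d}$. So $F$ is bounded in $L^q$ for $q=d/(d-\alpha/2)$. The $W^{1,q}$ estimate for Neumann problems with continuous coefficients on $C^1$ domains [AQ] gives $\|\nabla W\|_q\le C$. Since $|\int W\,d\mu|\le C$, Sobolev's inequality gives $\|W\|_\beta\le C$.

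Next, $|Q(x)-x|\le C|x|^{1+\alpha}$ implies $|g^0(Q(x))-g^0(x)|\le C|x|^{1-d+\alpha}$, and this function lies in $L^\beta(\Omega)$. The first claim follows. For the second, take $\zeta=-\partial_j\eta_r$, let $r\to0$, and use Fatou's lemma. ∎

## 3. Rigidity and the proof of Theorem A

We use the following form of Minty's argument.

**(M)** Let $S$ be continuous and strictly monotone on a closed convex set $E$ with nonempty interior. Let $x\in E$ and $y\in S(E)$. If $(y-S(x'))\cdot(x-x')\ge0$ for a.e. $x'\in E$, then $y=S(x)$.

To see this, write $y=S(x'')$ and, by continuity, take $x'=(x+x'')/2$.

Suppose that a sequence of empirical measures on $\overline{\Omega'}$ converges weakly to $P$. By compactness and uniqueness, the Brenier maps converge a.e. to $Q$. Applying (M) to limit points of their graphs shows that the convergence is uniform on $\overline\Omega$. Thus $\|D\|_\infty\le\delta$ whenever $P_n$ lies in a suitable weak neighbourhood of $P$. Hoeffding's inequality gives
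$$\mathbb P(\|D\|_\infty>\delta)\le C_\delta e^{-c_\delta n}.\tag{4}$$

Call the sample *$\delta$-regular at $(x,s)$* if $|P_n(E)-P(E)|\le\delta|E|$ for every cube $E$ of the grid of mesh $\delta s$ that meets $B_{s/\delta}(Q(x))$. By Bernstein's inequality, this fails with probability at most $C_\delta\exp(-c_\delta ns^d)$.

**Lemma 4.** *For all $K\ge1$ and $\varepsilon>0$ there is $\delta>0$ with the following property. If $x\in\overline\Omega$, $M(x)\le s\le\delta$, and the sample is $\delta$-regular at $(x,s)$, then any two values of $D$ on $\overline\Omega\cap B_{Ks}(x)$ differ by at most $\varepsilon s$.*

*Proof.* Suppose not, and take counterexamples $x_k,s_k,P_{n_k}$ with $\delta_k\to0$. On $\Omega_k=(\Omega-x_k)/s_k$ define
$$S_k(x)=\frac{Q_{n_k}(x_k+s_kx)-Q(x_k)}{s_k},\qquad \widetilde Q_k(x)=\frac{Q(x_k+s_kx)-Q(x_k)}{s_k}.$$
Then $|S_k-\widetilde Q_k|\le(1+|x|)^{1/4}$ and $|\widetilde Q_k(x)|\ge c|x|$. Along a subsequence:

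- $\Omega_k$ converges to a set $H$, which is $\mathbb R^d$ or a half-space;
- $\widetilde Q_k\to A_0x$ locally uniformly, with $A_0$ positive definite;
- $S_k\to\nabla\phi$ a.e. in $H$, with $\phi$ convex and $|\nabla\phi-A_0x|\le(1+|x|)^{1/4}$.

For $\chi\in C_c(\mathbb R^d)$, regularity of the samples gives
$$\int_{\Omega_k}\big[\chi(S_k)-\chi(\widetilde Q_k)\big]f(x_k+s_kx)\,dx=s_k^{-d}\int\chi\Big(\frac{y-Q(x_k)}{s_k}\Big)\,d(P_{n_k}-P)\to0.$$
The integrands on the left are supported in a fixed ball. Therefore $\nabla\phi$ and $A_0x$ push Lebesgue measure on $H$ to the same measure.

We claim that $\nabla\phi-A_0x$ is constant. Replacing $\phi$ by $\phi\circ A_0^{-1/2}$, we may assume for this purpose that $A_0=\mathrm{Id}$.

If $H=\mathbb R^d$, then $\nabla\phi$ preserves Lebesgue measure. So $\phi$ is an entire Alexandrov solution of $\det\nabla^2\phi=1$. Every such solution is a quadratic polynomial, by the Jörgens–Calabi–Pogorelov theorem [Fi, §4.3]. The growth bound then proves the claim.

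If $H$ is a half-space, translate source and target together and rotate, so that $H=\{x_d>0\}$. Then $\partial_d\phi\ge0$, so the even extension of $\phi$ is convex. Its gradient preserves Lebesgue measure on $\mathbb R^d$, and the first case applies.

Thus $\nabla\phi=A_0x+y_0$, and this map sends $\overline H$ onto $A_0\overline H$. The values of $S_k$ lie in $\widetilde Q_k(\overline{\Omega_k})$, so every limit point $(x,y)$ of the graphs of the $S_k$ has $y\in A_0\overline H$. By (M), $y=A_0x+y_0$. Hence $S_k-\widetilde Q_k\to y_0$ uniformly on $\overline{\Omega_k}\cap B_K$, a contradiction. ∎

**Proposition 5.** *For every $\varepsilon>0$ there are $K\ge1$ and $\delta\in(0,1/K)$ such that, if $M(x)\le s\le\delta$ and the sample is $\delta$-regular at $(x,s)$, then*
$$|D-P_ng_{x,Ks}|\le\varepsilon s\quad\text{on }\overline\Omega\cap B_s(x).$$

*Proof.* Lemma 2 gives $|\int\eta_{x,Ks}D-P_ng_{x,Ks}|\le CK^{-1/2}s$. Choose $K$ so that this is at most $\varepsilon s/2$. Then apply Lemma 4 with $K$ and $\varepsilon/2$. Its proof allows $\delta$ to be taken arbitrarily small. ∎

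**Proof of Theorem A.** We prove the stronger bound
$$\mathbb P(M(z)>t)\le C\exp\big(-cnt^d/\ell(t)\big).\tag{5}$$
We may assume that $t\le\operatorname{diam}\Omega'$ and $nt^d\ge\ell(t)$. Take $K,\delta$ from Proposition 5 with $\varepsilon=1/8$. For each $s=2^jt$, $j\ge1$, fix a maximal $s/4$-separated set $\mathcal N_s\subset\overline\Omega$.

Suppose that $M=M(z)>t$ and $\|D\|_\infty\le\delta/4$. The graph of $D$ is compact, so there is a point $x_0$ with
$$\rho:=|D(x_0)|=M^{3/4}(M+|x_0-z|)^{1/4}.$$
Then $M\le\rho\le M+|x_0-z|=\rho^4/M^3$. Choose $s=2^jt\in[2\rho,4\rho)$ and $x_1\in\mathcal N_s$ with $|x_1-x_0|\le s/4$. For every $x$,
$$|D(x)|\le\rho\Big(1+\frac{|x-x_0|}{M+|x_0-z|}\Big)^{1/4}\le\rho^{3/4}(\rho+|x-x_0|)^{1/4}\le s^{3/4}(s+|x-x_1|)^{1/4}.$$
So $M(x_1)\le s\le\delta$, while $|D(x_0)|>s/4$. By Proposition 5, either the sample is not $\delta$-regular at $(x_1,s)$, or $|P_ng_{x_1,Ks}|>s/8$.

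By Lemma 1, $|g_{x_1,Ks}|\le Cs^{1-d}$ and $P|g_{x_1,Ks}|^2\le Cs^{2-d}\ell(s)$. For fixed $(x_1,s)$, Bernstein's inequality therefore bounds the probability of either alternative by $C\exp(-cns^d/\ell(s))$. Since $|x_1-z|\le2s^4/t^3$, there are at most $C2^{3jd}$ possible points $x_1$ at level $j$. Together with (4), this gives
$$\mathbb P(M(z)>t)\le Ce^{-cn}+C\sum_{j\ge1}2^{3jd}\exp\big(-c2^{jd}nt^d/\ell(t)\big),$$
which proves (5).

If $M(z)\le t$, then $|D|\le2t$ on $B_t(z)$. A covering argument gives, for $t\le1$,
$$\mathbb P(\|D\|_\infty>2t)\le Ct^{-d}\exp\big(-cnt^d/\ell(t)\big).\tag{6}$$
This proves the uniform upper bounds.

*Lower bound for $d\ge3$.* Let $t=c_0(\log n/n)^{1/d}$, and take at least $ct^{-d}$ disjoint balls of radius $t$ in $\Omega'$. For small $c_0$, each is free of sample points with probability at least $n^{-1/2}$. These events are pairwise negatively correlated. By Chebyshev's inequality, some ball is empty with probability tending to one. In that case $\|D\|_\infty\ge t$.

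*Lower bound for $d=2$.* Let $r=n^{-1/20}$ and $N=\lfloor r^{-\lambda}\rfloor$, with $\lambda\in(0,1)$ small. Choose $c/N$-separated points $x_1,\dots,x_N$ in a fixed compact ball in $\Omega$. Let $g_k$ be the first component of $g_{0,r}$, formed in coordinates normalized at $x_k$. By Lemma 2 and (6), $\max_k|P_ng_k|\le C\|D\|_\infty$ with probability tending to one.

Lemmas 1 and 3 give $Pg_k^2\asymp\log(1/r)$, and $|Pg_kg_l|\le C(1+\log N)$ for $k\ne l$. So $P(g_k-g_l)^2\ge c\log n$ if $\lambda$ is small. Let $Z$ be the centred Gaussian vector with covariance $(Pg_kg_l)$. Sudakov's minoration and Gaussian concentration give $\max_kZ_k\ge c\log n$ with probability tending to one.

Finally, $|g_k|\le C/r$ and $N^{5/2}r^{-3}n^{-1/2}\to0$. Yurinskii's coupling [Po, Ch. 10] therefore places $(\sqrt nP_ng_k)_k$ within distance $1$ of a copy of $Z$, with probability tending to one. This gives $\|D\|_\infty\ge c(\log n)/\sqrt n$. ∎

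## 4. The plane: proof of Theorem B

Use normalized coordinates, and write $I=I(\cdot;0)$. Fix $\lambda\ge1$ and $\varepsilon>0$. Take $K,\delta$ from Proposition 5, and put $s=\lambda/r_n$ and $r=Ks$.

Since $ns^2\to\infty$, the sample is $\delta$-regular at $(0,s)$ with probability tending to one. By (5) and Proposition 5,
$$\limsup_n\mathbb P\big(r_n|D(0)-P_ng_{0,r}|>\varepsilon\lambda\big)\le Ce^{-c\lambda^2}.\tag{7}$$

Because $\beta>2$, Lemma 3 gives
$$P_ng_{0,r}-P_nI=(P_n-P)(I^0*\eta_r-I^0)+O_{\mathbb P}(n^{-1/2}).$$
The function $I^0*\eta_r-I^0$ is bounded by $C/|y|$, and it vanishes outside $B_r$ by the mean value property. Its restriction to $|y|\le n^{-1/2}$ has $L^1$ norm $O(n^{-1/2})$. The remaining part has squared $L^2$ norm $O(\log(r\sqrt n))=O(\log\log n)$. Hence $r_n(P_ng_{0,r}-P_nI)\to0$ in probability. Taking $\lambda$ large and then $\varepsilon$ small in (7) proves (1).

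The same estimates give $P_nI=(P_n-P)h_n+O_{\mathbb P}(n^{-1/2})$, where $h_n=I^0\mathbf 1_{\{|y|>n^{-1/2}\}}$. Moreover,
$$P(h_n\otimes h_n)=\int_{n^{-1/2}<|y|<1}\frac{y\otimes y}{4\pi^2|y|^4}\,dy+O(1)=\frac{\log n}{8\pi}\,\mathrm{Id}+O(1).$$
Since $Ph_n=O(1)$ and $|h_n|\le\sqrt n=o(\sqrt{n\log n})$, Lindeberg's theorem applies. For distinct base points the singularities are separated, so the cross-covariances are $O(1)$. This gives joint convergence with independent limits. ∎

## 5. A deterministic locality theorem

In this section constants depend only on $d$. Let $R$ be large and put $m=\log R$. Let $\Pi\subset\mathbb R^d$ be locally finite, with no three points collinear.

A convex function $\phi$ on $B_R$ is an *$R$-potential for $\Pi$* if:

- $\nabla\phi(x)\in\Pi$ and $|\nabla\phi(x)-x|\le m$ for a.e. $x\in B_R$;
- for each $Y\in\Pi\cap B_{R/2}$, the volume of $\{\nabla\phi=Y\}$ differs from $1$ by at most $R^{-3}$.

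**Theorem D.** *There are $\gamma>0$, $C$ and $R_0$ such that, for $R\ge R_0$, any two $R$-potentials $\phi_0,\phi_1$ for the same $\Pi$ satisfy*
$$\operatorname{osc}_{B_{\sqrt R}}(\phi_0-\phi_1)\le CR^{-\gamma}\big(1+\operatorname{osc}_{B_R}(\phi_0-\phi_1)\big).$$

The difference of the dual weights solves a linear equation on the graph of adjacent cells. This graph Laplacian appears in [KMT], and Feng [Fe] uses its random walk to study the cost. We have no uniform bounds on its individual conductances. We show that convexity still gives a large-scale Sobolev inequality with a constant independent of $m$, and then follow De Giorgi and Moser. Large-scale regularity for differences of solutions is an idea from nonlinear homogenization [AFK].

*Proof.* **Step 1: the equation.** Let $S=\Pi\cap B_{R/2}$. For $Y\in S$ and $k=0,1$, put
$$h_k(Y)=\sup_{x\in B_R}\big(x\cdot Y-\phi_k(x)\big).$$
For $t\in[0,1]$ and $x\in\mathbb R^d$ define
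$$w=h_1-h_0,\qquad h_t=h_0+tw,\qquad\psi_t(x)=\max_{Y\in S}\big(x\cdot Y-h_t(Y)\big).$$
Let $V_t(Y)$ be the set where $Y$ attains the maximum. For $k=0,1$ we have $\psi_k=\phi_k$ on $B_{R/2-m}$.

The inequalities defining $V_t(Y)$ are linear in $(x,h_t)$, so
$$V_t(Y)\supset(1-t)\{\nabla\phi_0=Y\}+t\{\nabla\phi_1=Y\}.$$
By the Brunn–Minkowski inequality,
$$|V_t(Y)\cap B_m(Y)|\ge1/2.\tag{8}$$

We claim that
$$|x-Y|\le8m\quad\text{whenever }x\in V_t(Y)\text{ and one of }x,Y\text{ lies in }B_{R/4}.\tag{9}$$
Suppose not. Take $x'\in[x,Y]$ at distance $4m$ from an endpoint lying in $B_{R/4}$. There is $Y'\in S$ with $|Y'-x'|\le m$. By (8) there is $x''\in V_t(Y')$ with $|x''-x'|\le2m$. The vectors $x-x''$ and $Y-Y'$ make angles at most $\pi/6$ with $x-Y$ and $Y-x$, respectively. Their inner product is thus negative, which contradicts monotonicity.

Let $F_t(Y,Y')=V_t(Y)\cap V_t(Y')$. For distinct sites, at least one of which lies in $B_{R/4}$, put
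$$\omega_t(Y,Y')=\frac{\mathcal H^{d-1}(F_t(Y,Y'))}{|Y-Y'|},\qquad\omega=\int_0^1\omega_t\,dt,$$
and define $\mathcal Lu(Y)=\sum_{Y'}\omega(Y,Y')(u(Y')-u(Y))$. By (9), $\omega(Y,Y')>0$ implies $|Y-Y'|\le16m$.

For $Y\in S\cap B_{R/4}$, the set $V_t(Y)$ is a bounded polytope with nonempty interior. Its defining half-spaces have distinct normals, independent of $t$. The derivative of its volume with respect to the position of a bounding hyperplane is the area of the corresponding face. Integrating in $t$ gives
$$\mathcal Lw(Y)=|V_1(Y)|-|V_0(Y)|,\qquad\text{so}\qquad|\mathcal Lw|\le2R^{-3}\ \text{ on }S\cap B_{R/4}.\tag{10}$$

The distributional Laplacian of $\psi_t$ is the positive measure
$$\Delta\psi_t=\sum_{\{Y,Y'\}}|Y-Y'|\,\mathcal H^{d-1}|_{F_t(Y,Y')}.$$
For a cutoff $\chi$ we have $\int\chi\,\Delta\psi_t=d\int\chi-\int\nabla\chi\cdot(\nabla\psi_t-x)$. With (9), this gives $\Delta\psi_t(B_{s+9m}(x))\le Cs^d$ whenever $s\ge m$ and $B_s(x)\subset B_{R/10}$.

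Give each site the weight
$$\sigma(Y)=1+\sum_{Y'}\omega(Y,Y')|Y-Y'|^2.$$
The bound on $\Delta\psi_t$ and a count of cells by volume show that, for balls in $B_{R/10}$,
$$\sigma(B_s(x))\le Cs^d\quad(s\ge m),\qquad\sigma(B_s(x))\ge cs^d\quad(s\ge2m).\tag{11}$$

**Step 2: a Sobolev inequality.** Write
$$\mathcal E(u;E)=\sum_{Y,Y'\in S\cap E}\omega(Y,Y')(u(Y)-u(Y'))^2,$$
and define $\mathcal E_t$ in the same way using $\omega_t$. Let $q=2d/(d-1)$. We claim that, for $\sqrt R\le s\le R/20$,
$$\inf_{\bar u\in\mathbb R}\|u-\bar u\|^2_{L^q(B_s,\sigma)}\le Cs\,\mathcal E(u;B_{2s}).\tag{12}$$

Choose $t$ with $\mathcal E_t(u;B_{2s})\le\mathcal E:=\mathcal E(u;B_{2s})$. Put
$$U=u\circ\nabla\psi_t,\qquad\overline U=U*\eta_m,\qquad e(x)^2=\mathcal E_t(u;B_{12m}(x))\quad(x\in B_{3s/2}).$$
Then $e^2\le\mathcal E$ and $\int e^2\le Cm^d\mathcal E$. Hence $\|e\|_q\le Cm^{d/q}\mathcal E^{1/2}$.

The function $U$ is piecewise constant. By Cauchy–Schwarz over the faces, its total variation satisfies
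$$|\nabla U|(B_{3m}(x))\le e(x)\,\Delta\psi_t(B_{3m}(x))^{1/2}\le Cm^{d/2}e(x).\tag{13}$$
Thus $|\nabla\overline U|\le Cm^{-d/2}e$, and $\int_{B_{3s/2}}|\nabla\overline U|^2\le C\mathcal E$. The Euclidean Sobolev–Poincaré inequality gives a constant $\bar u$ with
$$\|\overline U-\bar u\|_{L^q(B_{3s/2})}\le C(s\mathcal E)^{1/2}.$$

Let $Y\in S\cap B_s$ and $x\in B_m(Y)$. By (8), $U=u(Y)$ on a subset of $B_{3m}(x)$ of volume at least $1/2$. The $L^1$ Poincaré inequality and (13) give
$$|u(Y)-\overline U(x)|\le Cm^{1+d/2}e(x).$$
Take $q$-th powers, average over $x\in B_m(Y)$, and sum over $Y$ using (11). This yields
$$\|u-\bar u\|_{L^q(B_s,\sigma)}\le C\|\overline U-\bar u\|_q+Cm^{1+d/2}\|e\|_q\le C\big(s^{1/2}+m^{d+1/2}\big)\mathcal E^{1/2}.$$
For large $R$ we have $m^{2d+1}\le s$, and (12) follows. If $u$ vanishes on a fixed fraction of $B_s$, measured by $\sigma$, we may take $\bar u=0$ after enlarging $C$.

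From now on, $\sqrt R\le s\le R/100$. In sums over ordered pairs $(Y,Y')$, a prime denotes evaluation at $Y'$.

**Step 3: local boundedness.** We claim that if $u\ge0$ and $\mathcal Lu\ge-s^{-2}$ on $S\cap B_{2s}$, then
$$\max_{S\cap B_s}u\le C\big(1+s^{-d/2}\|u\|_{L^2(B_{2s},\sigma)}\big).\tag{14}$$
For $K\ge1$ and $0\le j\le J=\lceil\log s\rceil$, put
$$u_j=\big(u-K(1-2^{-j})\big)_+,\qquad s_j=\big(\tfrac32+2^{-j-1}\big)s-16mj,\qquad a_j=K^{-2}s^{-d}\sum_{B_{s_j}}\sigma u_j^2.$$
Note that $s_J\ge s$. Let $\chi$ be a cutoff equal to $1$ on $B_{s_{j+1}}$, vanishing outside $B_{s_j-16m}$, with Lipschitz constant $2^{j+2}/s$. We have
$$u_{j+1}\mathcal Lu_{j+1}\ge-s^{-2}u_{j+1},\qquad u_{j+1}\le2^{j+1}u_j^2.$$
Summation by parts therefore gives
$$\mathcal E(\chi u_{j+1};B_{8s})=-2\sum\chi^2u_{j+1}\mathcal Lu_{j+1}+\sum\omega\,u_{j+1}u_{j+1}'(\chi-\chi')^2\le C4^jK^2s^{d-2}a_j.$$
The support of $\chi u_{j+1}$ has $\sigma$-measure at most $4^{j+1}s^da_j$. Hölder's inequality, with $1-2/q=1/d$, and (12) on $B_{4s}$ now give
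$$a_{j+1}\le C8^ja_j^{1+1/d}.$$
Take $K$ to be a large multiple of the bracket in (14). Then $a_0$ is small, and induction gives $a_j\le8^{-dj}a_0$. In particular $a_J\le s^{-d}$. Since $\sigma\ge1$, we get $u_J\le K$ on $B_s$. So $u\le2K$ there, which is (14).

**Step 4: decay of oscillation.** Let $\Lambda$ be the oscillation of $w$ on $S\cap B_{10s}$. Let $\theta\in(0,1/2)$ be chosen below, and suppose that $\theta\Lambda\ge2s^2R^{-3}$. Replacing $w$ by $-w$ if necessary, we may assume that
$$b=\theta+\Lambda^{-1}\big(w-\min_{S\cap B_{10s}}w\big)$$
is at least $1/2$ on half of $B_{2s}$, measured by $\sigma$. By (10), $|\mathcal Lb|\le s^{-2}b$ on $S\cap B_{10s}$.

Let $\chi$ be a cutoff equal to $1$ on $B_{4s}$ and $0$ outside $B_{8s}$, with Lipschitz constant $C/s$. Sum the identity
$$\Big(\chi\sqrt{b'/b}-\chi'\sqrt{b/b'}\Big)^2=(\chi-\chi')^2-(b-b')\Big(\frac{\chi^2}b-\frac{\chi'^2}{b'}\Big)$$
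against $\omega$, over pairs on which $\chi$ does not vanish identically. Where $\chi=\chi'=1$, the left side is at least $(\log b-\log b')^2$. Hence
$$\mathcal E(\log b;B_{4s})\le\sum\omega(\chi-\chi')^2+2\sum\chi^2\,\frac{\mathcal Lb}b\le Cs^{d-2}.$$

The function $u=(-\log2b)_+$ vanishes on half of $B_{2s}$. By (11) and (12), $\|u\|^2_{L^2(B_{2s},\sigma)}\le Cs^d$. Since $u$ is a convex function of $b$ with slope at most $1/b$ in absolute value, we also have $\mathcal Lu\ge-s^{-2}$ on $B_{2s}$. So (14) gives $u\le C_1$ on $B_s$, with $C_1$ independent of $\theta$.

Choose $\theta=e^{-C_1}/4$. Then $b\ge2\theta$ on $B_s$. Including the case $\theta\Lambda<2s^2R^{-3}$, we have proved
$$\operatorname{osc}_{S\cap B_s}w\le(1-\theta)\operatorname{osc}_{S\cap B_{10s}}w+Cs^2R^{-3}.$$
Iteration gives $\operatorname{osc}_{S\cap B_{2\sqrt R}}w\le CR^{-\gamma}(1+\operatorname{osc}_Sw)$.

Finally, the definition of $h_k$ gives $\operatorname{osc}_Sw\le\operatorname{osc}_{B_R}(\phi_0-\phi_1)$. It also gives
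$$w(\nabla\phi_1(x))\le\phi_0(x)-\phi_1(x)\le w(\nabla\phi_0(x))$$
for a.e. $x\in B_{\sqrt R}$. The theorem follows. ∎

## 6. Dimensions $d\ge3$: proof of Theorem C

Use normalized coordinates, and put
$$L=n^{1/d},\qquad\mathcal Y_n=\{LX_i\}_{i\le n},\qquad\phi_n(x)=L^2\big(\varphi_n(x/L)-\varphi_n(0)\big).$$
The point process $\mathcal Y_n$ has intensity $p(y/L)$ on $L\Omega'$.

### 6.1. The potential is local up to a polylogarithmic error

With $m=\log R$ and $R'=R^{d+3}$, define
$$k_x(y)=(\Gamma*\eta_m)(y-x)-(\Gamma*\eta_m)(y),\qquad u_R(x;\Pi)=\sum_{Y\in\Pi\cap B_{R'}}k_x(Y)-\int_{B_{R'}}k_x.$$

**Proposition 6.** *Fix a sufficiently small $\delta>0$, and let $n^\delta/2\le R\le n^\delta$. With probability at least $1-C/R$, the function $\phi_n$ is an $R$-potential for $\mathcal Y_n$, and*
$$\big|\phi_n(x)-\tfrac12|x|^2-u_R(x;\mathcal Y_n)\big|\le m^4\qquad\text{for all }x\in B_R\cap\mathbb Z^d.\tag{15}$$

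*Proof.* We may assume that $n$ is large. By (6), we may work on the event $\|D\|_\infty\le m/(2L)$. Uniformly for $|x|\le CR$,
$$LQ(x/L)=x+o(1),\qquad L^2\big(\varphi(x/L)-\varphi(0)\big)=\tfrac12|x|^2+o(1),$$
and $f(x/L)=1+o(R^{-3})$. Since $Q$ is bi-Lipschitz, the cell of any $Y\in\mathcal Y_n\cap B_{R/2}$ lies in $B_{CR}$, and therefore in $B_m(Y)$. Its mass under $f(x/L)\,dx$ is $1$. So $\phi_n$ is an $R$-potential.

For $x\in B_R$, let $\zeta=\eta_{m/L}(\cdot-x/L)-\eta_{m/L}$. Then
$$\Big|v(x/L)-v(0)-\int\zeta v\Big|\le m^2/L^2.$$
Telescope each of the two bumps through the radii $2^jm/L$, up to a radius in $[R/L,2R/L]$. This writes $\zeta$ as a sum of at most $Cm$ terms: differences of consecutive bumps, and the difference of the two largest bumps. Each term is $Cr$ times an atom of some radius $r\ge m/L$. By the second bound of Lemma 2, each contributes an error of at most $Cm^2/L^2$. Thus
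$$\big|\phi_n(x)-\tfrac12|x|^2-L^2(P_n-P)g_\zeta\big|\le Cm^3.$$

The function $\zeta$ is also $CR^{d+2}/L$ times a single $(0,2R/L)$-atom. Since $1<\beta<2$, the von Bahr–Esseen inequality gives $\mathbb E|(P_n-P)h|\le Cn^{1/\beta-1}\|h\|_{L^\beta(P)}$. Here $n^{1/\beta-1}=L^{-1-\alpha/2}$. So Lemma 3 gives
$$\mathbb E\big|L^2(P_n-P)(g_\zeta-\Gamma*\zeta)\big|\le CR^{d+2}L^{-\alpha/2}.$$

By scaling,
$$L^2(P_n-P)(\Gamma*\zeta)=\sum_{Y\in\mathcal Y_n}k_x(Y)-\int_{L\Omega'}k_x(y)\,p(y/L)\,dy.$$
Outside $B_{R'}$ we have $|k_x(y)|\le CR|y|^{1-d}$. That region therefore contributes a centred variable of variance at most $CR^2/R'$. Inside $B_{R'}$, replacing $p(y/L)$ by $1$ costs at most $C(R')^{d+1}/L=o(1)$.

By Markov's inequality, Chebyshev's inequality and a union bound over $x$, (15) fails on our event with probability at most
$$CR^d\big(R^{d+2}L^{-\alpha/2}+R^2/R'\big)\le C/R.\qquad∎$$

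### 6.2. Construction of the limit

By Poisson approximation, the total variation distance between $\mathcal Y_n\cap B_\rho$ and a unit Poisson process on $B_\rho$ is at most $C(\rho^{2d}/n+\rho^{d+1}/L)$. So we can couple the samples with a single unit Poisson process $\Pi$ in such a way that, for some $\lambda>0$,
$$\mathbb P\big(\mathcal Y_n\cap B_{n^\lambda}\ne\Pi\cap B_{n^\lambda}\big)\le Cn^{-\lambda}.\tag{16}$$

By a *model for $\Pi$* we mean a pair $(\mu,P)$, base points $z_n$ in a compact subset of $\Omega$, and a sample of each size $n$, normalized at $z_n$, such that (16) holds for some $\lambda>0$. Samples of different sizes need not be nested. Any two models can be realized together, conditionally independently given $\Pi$.

Let $\phi_n$ and $\phi'_{n'}$ come from two models, possibly the same, with $n\le n'\le2n$. Take $R=n^\delta$, with $\delta$ small enough that $R'\le n^\lambda$ for both models. With probability at least $1-C/R$, both functions are $R$-potentials for $\Pi$ and satisfy (15) with the *same* function $u_R(\cdot;\Pi)$. Their difference is $2m$-Lipschitz on $B_R$, so its oscillation there is at most $Cm^4$.

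Both functions vanish at $0$. Theorem D therefore gives $\kappa_1>0$ such that
$$\mathbb P\Big(\sup_{B_{n^{\kappa_1}}}|\phi_n-\phi'_{n'}|>Cn^{-\kappa_1}\Big)\le Cn^{-\kappa_1}.$$
By Borel–Cantelli, $\phi_{2^k}$ converges almost surely, locally uniformly, to a convex function $\Psi$ that does not depend on the model. Summing over dyadic sample sizes gives, for every model,
$$\mathbb P\Big(\sup_{B_{n^{\kappa_1}}}|\phi_n-\Psi|>Cn^{-\kappa_1}\Big)\le Cn^{-\kappa_1}.\tag{17}$$
Two conditionally independent copies of a model have the same limit, so $\Psi$ is a function of $\Pi$. Put $T=\nabla\Psi$.

Consider the model in which $\mu=P$ is uniform on the centred ball of volume one and $z_n=0$. Moving the base point to $\xi/L$ produces a model for $\Pi-\xi$. Applying an orthogonal map $O$ produces a model for $O\Pi$. Hence $T$ is equivariant under all isometries.

In this model $\sup_{B_3}|\nabla\phi_n|\le6+LM(0)$. Passing to the limit in (5) gives
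$$\mathbb P\big(\sup\nolimits_{B_2}|T|>t\big)\le Ce^{-ct^d}.\tag{18}$$

For a.e. $x$, the sequence $\nabla\phi_{2^k}(x)$ converges to $T(x)$ and eventually lies in the discrete set $\Pi$. So it eventually equals $T(x)$. By Fatou's lemma, each fibre of $T$ has volume at most one. By the mass transport principle, the fibre of a typical point has mean volume one. So all fibres have volume one, and $T$ is an allocation.

### 6.3. The limit is the Huesmann–Sturm allocation

Let $T'$ be any allocation with $\mathbb E|T'(0)|^2<\infty$. Put $\psi=\Psi-|x|^2/2$ and $\psi^r=\psi*\eta_r$.

The field $\nabla\psi$ is stationary and ergodic. It has all moments by (18), and it has mean zero by isotropy. The mean ergodic theorem gives $\nabla\psi^r(0)\to0$ in every $L^k$, $k<\infty$, as $r\to\infty$. On a unit cube, $\sup|\nabla^2\psi^r|$ has $L^k$ norm $O(1/r)$. Summing over unit cubes with $k>2d$, we obtain
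$$Z_r:=\sup_x\,(1+|x|)^{-1/2}|\nabla\psi^r(x)|\to0\quad\text{in }L^4.$$

Give each $Y\in\Pi$ the translation-invariant mark
$$\vartheta(Y)=\psi^r(Y)-\inf_x\big(\psi(x)+\tfrac12|x-Y|^2\big).$$
By convexity of $\Psi$, the infimum is attained on the fibre $T^{-1}(Y)$. Therefore
$$\tfrac12|T'(0)|^2-\tfrac12|T(0)|^2\ge\big[\psi^r(T'(0))-\psi^r(T(0))\big]-\big[\vartheta(T'(0))-\vartheta(T(0))\big].$$

By the mass transport principle, $\vartheta(T'(0))$ and $\vartheta(T(0))$ both have the law of the mark of a typical point. This law is integrable, because $\vartheta(T(0))=\psi^r(T(0))-\psi(0)-|T(0)|^2/2$. So the second bracket has mean zero.

The first bracket is bounded by $Z_r\big[(1+|T'(0)|)^{3/2}+(1+|T(0)|)^{3/2}\big]$, which tends to zero in $L^1$ by Hölder's inequality. Thus $\mathbb E|T(0)|^2\le\mathbb E|T'(0)|^2$. By the uniqueness theorem of [HS], $T$ is their allocation.

### 6.4. Convergence in total variation

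Let $\tau=Cn^{-\kappa_1}$, and write $T_n(0)=LQ_n(0)\in\partial\phi_n(0)$. Outside an event of polynomially small probability, (16), (17) and Theorem A give
$$|\phi_n-\Psi|\le\tau\ \text{ on }B_1,\qquad T_n(0)\in\Pi\cap B_{\log n}.$$

Suppose in addition that $\Psi$ is affine on $B_{\sqrt\tau}$. Then on that ball
$$T_n(0)\cdot x\le\phi_n(x)\le T(0)\cdot x+\tau,$$
so $|T_n(0)-T(0)|\le\sqrt\tau$. This forces $T_n(0)=T(0)$, unless two points of $\Pi\cap B_{1+\log n}$ lie within distance $\sqrt\tau$ of each other. That event has probability at most $C(\log n)^d\tau^{d/2}$.

Let $N$ be the number of fibres of $T$ meeting $B_2$. By (18) and Poisson moment bounds, $\mathbb EN^2<\infty$. The fibre boundaries in $B_2$ lie in at most $N^2$ hyperplanes. Averaging over centres in $B_1$ and using stationarity gives
$$\mathbb P(\Psi\text{ is not affine on }B_{\sqrt\tau})\le C\sqrt\tau\,\mathbb EN^2.$$
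We conclude that $\mathbb P(T_n(0)\ne T(0))\le Cn^{-\kappa}$ for some $\kappa=\kappa(d,\alpha)>0$.

For distinct $z_1,\dots,z_k$, the neighbourhoods of the points $Q(z_j)$ used in (16) are disjoint for large $n$. The same Poisson approximation couples one sample simultaneously with $k$ independent Poisson processes. Applying the last estimate at each point, and undoing the normalizations, proves (i).

### 6.5. Failure of the linear expansion

The upper tail bound for $T(0)$ is (18). The lower bound is the probability that $\Pi$ has no point in $\overline{B_t}$.

Let $\xi_i$ be the first coordinate of $I^0(LX_i)$. By Lemma 3, the von Bahr–Esseen inequality and the homogeneity of $I^0$, the first coordinate of $L\,P_nI(\cdot;0)$ equals
$$\Sigma_n+O_{\mathbb P}(L^{-\alpha/2}),\qquad\Sigma_n=\sum_{i=1}^n(\xi_i-\mathbb E\xi_i).$$
Homogeneity also gives $n\mathbb P(|\xi_1|>t)\to c_dt^{-d/(d-1)}$, with $c_d>0$. Let $\xi_1'$ be an independent copy of $\xi_1$. The symmetrization inequalities [Fel, §V.5] give
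$$\mathbb P(|\Sigma_n|>t)\ge\tfrac14\Big(1-\exp\big(-n\mathbb P(|\xi_1-\xi_1'|>2t)\big)\Big).$$
Now $\mathbb P(|\xi_1-\xi_1'|>2t)\ge\mathbb P(|\xi_1|>3t)\,\mathbb P(|\xi_1'|\le t)$, and the last factor tends to $1$. This proves the polynomial lower bound in (ii).

For large $t$, that bound is incompatible with (1), because Theorem A gives $\mathbb P(n^{1/d}|D(z)|>t)\le Ce^{-ct^d}$. ∎
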